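\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Fluctuation Exponents Below One Third]
{Fluctuation Exponents Below One Third in Directed First Passage Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{first passage percolation, fluctuation exponent, KPZ, coalescence}
\subjclass[2020]{Primary 60K35}

\begin{abstract}
We consider directed first passage percolation among Poisson sites in $d+1$ dimensions, with a quadratic cost for transverse motion and an arbitrary distribution of passage times in $[0,1)$. It is shown that for every $d\ge2$ there is an exponent $\chi<1/3$ for which the passage time $a_{0n}$ is exponentially concentrated about $n\mu$ on scale $n^\chi$. In particular $Ea_{0n}-n\mu=O(n^\chi)$, and the wandering exponent is less than $2/3$. Thus in three and more dimensions both exponents are strictly smaller than the planar KPZ values.
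\end{abstract}
\maketitle

\section{Introduction}

Let $a_{0n}$ be the passage time over distance $n$ in a model of first passage percolation (FPP), and let $\mu$ be the time constant. The random and nonrandom parts of $a_{0n}-n\mu$ are both expected to have order $n^\chi$, with $\chi$ depending only on the dimension. In the plane the prediction is $\chi=1/3$, as confirmed for solvable models in \cite{BDJ99,Jo00}. In higher dimensions the exponent is believed to be smaller. For three dimensions Kim and Kosterlitz \cite{KK89} proposed $1/4$, and simulations \cite{PP15} give about $0.24$.

The rigorous upper bounds in these dimensions have stayed near $1/2$. Kesten \cite{Ke93} proved concentration on scale $n^{1/2}$, and Alexander \cite{Al93} deduced that $Ea_{0n}-n\mu=O(n^{1/2}\log n)$. The scale of concentration was reduced to $(n/\log n)^{1/2}$ in \cite{BKS03,BR08}. Alexander \cite{Al11} then obtained $Ea_{0n}-n\mu=o(n^{1/2})$ for directed lattice FPP, and pointed out that the truth should be a smaller power. Exponents $\frac12-\ve$ were reached recently for rotationally invariant continuum models, by Basu, Sidoravicius and Sly \cite{BSS23,BSS26} in the plane and by Armstrong and Bou-Rabee \cite{AB26} in all dimensions. None of these results shows that the exponent in three dimensions differs from $1/3$. We prove this here for a directed continuum model.

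The model is as follows. Write points of $\RR^{d+1}$ as $(t,x)$, and call $t$ the time. Each hyperplane $\{t\}\times\RR^d$ with $t\in\ZZ+\frac12$ carries an independent Poisson process of \emph{sites}, of a fixed positive intensity. The sites have i.i.d.~\emph{passage times} $\omega(t,x)$ with a distribution $\nu$ on $[0,1)$, and $\omega=1$ at all other points. A \emph{path} over $[s,t]$ is a continuous piecewise linear map $\gamma:[s,t]\to\RR^d$, and its passage time is
\[
 T(\gamma)=\int_s^t|\dot\gamma(u)|^2\,du+\sum_{u\in(s,t]\cap(\ZZ+\frac12)}\omega(u,\gamma(u)).
\]
A \emph{geodesic} is a path which minimizes $T$ among those with the same endpoints. Let $\Gamma_n$ be the geodesic from $(0,0)$ to $(n,0)$, and put $a_{0n}=T(\Gamma_n)$. By subadditivity,
\[
 \mu=\lim_n\frac{Ea_{0n}}n=\inf_n\frac{Ea_{0n}}n .
\]
This is the variational problem for the inviscid Burgers (or KPZ) equation with Poisson forcing, studied for $d=1$ by Bakhtin, Cator and Khanin \cite{BCK14}, with the forcing applied at discrete times as in \cite{Ba16}. Our main result is the following.

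\begin{theorem}\label{main}
Let $d\ge2$. For every intensity and every $\nu$ there exist $\chi<1/3$ and $C,c>0$ such that for all $n\ge1$ and $t>0$,
\begin{equation}\label{conc}
 P\big(|a_{0n}-n\mu|>tn^{\chi}\big)\le Ce^{-ct},\qquad
 P\Big(\max_s|\Gamma_n(s)|>tn^{(1+\chi)/2}\Big)\le Ce^{-ct}.
\end{equation}
In particular, $0\le Ea_{0n}-n\mu=O(n^\chi)$ and $\operatorname{Var}a_{0n}=O(n^{2\chi})$.
\end{theorem}

The gap $1/3-\chi$ given by the proof is small and is not explicit. The proof uses the invariance of the sites under shears, so it does not cover lattice FPP.

Several of the tools have precedents. Our integration by parts (Lemma \ref{ibp}) is a zero temperature Poisson analog of the one used by Gu and Quastel \cite{GQ24} for the one-dimensional KPZ equation, where there is likewise no contribution after two paths meet. Related identities between covariance and coalescence in solvable planar models are in \cite{GQX26,RSZZ26}. The use of record scales and the estimates of Section \ref{S:apriori} follow ideas from \cite{Al93,BSS23,AB26}. Lemma \ref{close} is a resampling argument in the spirit of \cite{BK93}, and good scales are counted much as in \cite{GM21}. The main new step is a cancellation, Lemma \ref{cancel}, which is not available in the plane.

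\section{Proof of Theorem \ref{main}}\label{S:proof}

Consider the geodesics from two points to a distant hyperplane. We will see that the gradient of the covariance of their passage times is the mean of a bounded vector $K$, which records the direction from which one geodesic joins the other. The boundedness of $K$ alone gives the exponent $1/3$. When $d=1$ the geodesics are ordered and $K$ has a fixed sign. When $d\ge2$ they can trade places before they meet, and this reverses $K$. We show that at a positive fraction of the scales the trade can be made with probability bounded below, and without any effect on the later evolution. Each such scale cancels a fixed fraction of $EK$, so that $EK$ is polynomially small.

It is convenient to maximize. The \emph{gain} of a path over $[s,t]$ is $L(\gamma)=\mu(t-s)-T(\gamma)$, and $L(x,s;y,t)$ is the largest gain of a path from $(s,x)$ to $(t,y)$. The \emph{surplus} is
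\[
 G(x,s;y,t)=L(x,s;y,t)+\frac{|y-x|^2}{t-s}.
\]
A \emph{shear} is a map $(t,x)\mapsto(t,x+\phi(t))$ with $\phi$ continuous and piecewise linear. Every shear preserves the law of the sites, and when $\phi$ is affine it also preserves geodesics and surpluses. So for integers $s$ and $m$, $G(x,s;y,s+m)$ has the law of $G_m=m\mu-a_{0m}$. Geodesics are linear between the sites they visit. Almost surely, different sequences of sites have different gains, whether the endpoints are fixed, free, or are themselves sites. Two paths \emph{meet} if they visit a common site. We write $B(z,R)$ for an open ball in $\RR^d$, $B(R)=B(0,R)$, and $\diam\gamma$ for the diameter of the range of $\gamma$.

A \emph{scale} is an integer power of $2$, at least $1$. Constants $C,c$ may depend on parameters already fixed, but never on a scale. Let $\|X\|=\inf\{a:Ee^{|X|/a}\le2\}$, and for a scale $m$ put
\[
 Q_m=\max_{l\le m}\,(m/l)^{1/4}\|G_l\|,\qquad W_m=(mQ_m)^{1/2},
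\]
the maximum being over scales. We call $m$ a \emph{$\beta$-record} if $Q_l\le(l/m)^\beta Q_m$ for all scales $l\le m$. To work in \emph{$m$-units} means to divide times by $m$, positions by $W_m$ and gains by $Q_m$. This preserves the form of the quadratic cost.

In given units, let $w(x)=\log(e+|x|)$ and $w(\gamma)=\max_tw(\gamma(t))$. A time interval is \emph{$Z$-regular} if
\[
 |G(x,s;y,t)|\le Z\max(w(x),w(y))
\]
for all $x,y$ and all real $s<t$ in the interval. The least such $Z$ is its \emph{regularity constant}. Regularity \emph{about $z$} is defined with $w(\cdot-z)$. By cutting a path at two points we see that, over a subinterval $[s,t]$ of a $Z$-regular interval,
\begin{equation}\label{diam}
 L(\gamma)\le3Zw(\gamma)-\frac{(\diam\gamma)^2}{t-s}.
\end{equation}
By cutting at one point we see that a geodesic stays within $(Zw(\gamma)(t-s))^{1/2}$ of its chord. The next two lemmas are proved in Section \ref{S:apriori}.

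\begin{lemma}\label{reg}
\textup{(i)} For all scales $k,m$ we have $k^{1/4}Q_m\le Q_{km}\le Ck^{3/4}Q_m$.

\textup{(ii)} In $m$-units, the regularity constant $Z$ of $[0,16]$ satisfies $\|Z\|\le C$.

\textup{(iii)} Given $R,\delta>0$ there is $\eta>0$ such that for large $m$, in $m$-units, the following holds with probability at least $1-\delta$. For $t\in\{\frac12,1\}$ and $x,y\in B(R)$, moving $x$ and $y$ by at most $\eta$ changes $L(x,0;y,t)$ by at most $\delta$.
\end{lemma}

Fix a large scale $n$. Let $h(x)=\max_yL(x,0;y,n)$, let $\Gamma^x$ be the path attaining this maximum, and let
\[
 V(x)=E\big(h(x)-h(0)\big)^2 .
\]

\begin{lemma}\label{lower}
There are $R_*,c>0$ such that if $n$ is a large $0.3$-record and $|x|=R_*W_n$, then $V(x)\ge cQ_n^2$.
\end{lemma}

If $\Gamma^0$ and $\Gamma^x$ meet, let $\tau^*+\frac12$ be the time of their first common site. Let $\Delta_0$ and $\Delta_x$ be the amounts by which $h(0)$ and $h(x)$ decrease when this site is deleted, and put
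\[
 K=4\min(\Delta_0,\Delta_x)\big(\Gamma^x(\tau^*)-\Gamma^0(\tau^*)\big).
\]
Put $K=0$ if the paths do not meet. A site saves at most $1$, so $\Delta_0,\Delta_x\le1$. For the same reason the velocity of $\Gamma^x$ jumps by at most $2$ at each site, for otherwise it would be better to skip the site. Since the two paths agree after they meet, we have $|K|\le8$.

\begin{lemma}\label{ibp}
For $x\neq0$ we have $\nabla V(x)=2EK$.
\end{lemma}

\begin{proof}
Let $\nabla_p$ denote the gradient in the position of the site $p$. Translating $x$ together with all sites does not change $h(x)$, so $\nabla h(x)=-\sum_p\nabla_ph(x)$, and this is bounded by $4n$. Since $h$ is stationary,
\[
 \nabla V(x)=2E\Big[h(0)\sum_p\nabla_ph(x)\Big].
\]
Let $a(p)$ and $b(p)$ be the increases in $h(0)$ and $h(x)$ when a site $p$, with its passage time, is added. These are Lipschitz and compactly supported in the position of $p$. The Mecke formula \cite[Theorem 4.1]{LP17} states that $E\sum_pF(p,\omega)=E\int F(p,\omega\cup\{p\})\,dp$, where $dp$ is the intensity measure. It gives
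\[
 \nabla V(x)=2E\int(h(0)+a)\nabla b\,dp=2E\int\min(a,b)\,\nabla(b-a)\,dp,
\]
because the two integrands differ by the gradient of $h(0)b+\frac12a^2-\frac12(a-b)_+^2$. Applying the Mecke formula in reverse, we obtain a sum over the sites common to $\Gamma^0$ and $\Gamma^x$. Now $\nabla_ph(x)$ is twice the jump in the velocity of $\Gamma^x$ at $p$. So only the first common site contributes, and its contribution is $K$.
\end{proof}

Our goal is to find $c_1>0$ such that, for large $n$,
\begin{equation}\label{goal}
 |EK|\le n^{-c_1}
\end{equation}
whenever
\begin{equation}\label{range}
 Q_n\ge n^{0.33}\quad\text{and}\quad n^{-1/400}\le|x|/W_n\le\log n .
\end{equation}
Assume \eqref{range} from now on. We first rewrite $K$ as the product of a sign and a vector which does not depend on where the paths came from.

For $\zeta\in\RR$, give each path from $(0,0)$ the \emph{value} $L(\gamma)$ and the \emph{label} $0$. Give each path from $(0,x)$ the value $L(\gamma)+\zeta$ and the label $1$. The \emph{profile} $g_t(y)$ is the best value of a path ending at $(t,y)$. Let $X$ be the best path over $[0,n]$. An \emph{$\ve$-tie} is a pair $(\tau,y)$, with $\tau\ge1$ an integer, such that $X$ visits a site $(\tau+\frac12,p)$ and $y\ne X(\tau)$ is a local maximum of $g_\tau(\cdot)-2|p-\cdot|^2$, at which this function is within $\ve$ of its maximum. The \emph{arms} of the tie are $X$ and the best path $Y$ to $(\tau,y)$. Note that $Y$, continued to $p$ and then along $X$, is within $\ve$ of optimal. Let $\sigma$ be the label of $Y$ minus the label of $X$. Let $\hat K=4\Delta(y-X(\tau))$, where $\Delta$ is the decrease in the best value when the site is deleted, except that $\hat K=0$ if this vector is longer than $8$. Define a measure on ties by
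\[
 \int F\,d\MM=\frac1{2\ve}\int_\RR E\sum_{\ve\text{-ties }(\tau,y)}F(\zeta,\omega,\tau,y)\,d\zeta .
\]

We will let $\ve\to0$ with everything else fixed. A tie with $\sigma\ne0$ requires $|\zeta-\xi|\le\ve$, where $\xi=h(0)-h(x)$. Suppose that this inequality holds and that $\ve$ is small, depending on $\omega$. Then $\Gamma^0$ and $\Gamma^x$ give the only sequences of sites which are within $\ve$ of optimal. If they do not meet there is no tie. If they meet, they a.s.~do so with different velocities, and there is exactly one tie, with $\tau=\tau^*$ and with these two paths as arms. For $\ve\le1$ the number of ties is at most $n$ times the number of sites and starting points in a fixed bounded region. So by dominated convergence,
\begin{equation}\label{limit}
\begin{gathered}
 \int\sigma\hat K\,d\MM\to EK,\qquad \limsup\MM(\sigma\ne0)\le1,\\
 \MM(\sigma\ne0,\text{ there is a second tie})\to0 .
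\end{gathered}
\end{equation}

We next describe the scales at which the arms can be exchanged. Fix an integer $S$, and let $t_m(\tau)$ be the largest element of $S+16m\ZZ$ not exceeding $\tau$. The \emph{bend} of a path at times $r_0<r_1<r_2$ is its mean velocity over $[r_0,r_1]$ minus its mean velocity over $[r_1,r_2]$. The definition involves parameters $R\ge1$, $\rho,\kappa,\delta\in(0,1)$ and a power of two $\Lambda$. Given a tie, use $m$-units with the origin of time at $t_m(\tau)$. Let $t'$ be the second largest multiple of $1/\Lambda$ not exceeding $\tau$, and let $t''=t'-1/\Lambda$. We say that $m$ is \emph{good} if it is a $0.3$-record in $[n^{0.01},n^{0.95}]$, if $\tau\ge8$ in these units, and if the following hold for some $z\in\ZZ^d$.
\begin{itemize}
\item[(G1)] Both arms stay in $B(z,R)$ during $[0,t']$.
\item[(G2)] $X(0)\ne Y(0)$. Every best path to a point of $\{1\}\times B(X(1),\rho)$ is at $X(0)$ at time $0$, and likewise for $Y$.
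\item[(G3)] For some multiple $s\in(2,t'')$ of $1/\Lambda$, the bends of the arms at $2,s,t''$ differ by at least $\kappa$.
\item[(G4)] The event $\mE_m(t')$, translated by $z$, occurs.
\end{itemize}
Here $\mE_m(t')$ is an event determined by the sites with times in $[0,t']$, with probability at least $1-\delta$. It is specified in the proof of Lemma \ref{cancel}.

\begin{lemma}\label{many}
There is a choice of $R,\rho,\kappa,\delta,\Lambda$ and of $c>0$ for which the following holds, whatever the events $\mE_m(t')$. Let $n$ be large, assume \eqref{range}, and let $S$ be independent of the sites and uniform in $\{1,\dots,n\}$. Then with probability at least $1-n^{-c}$, either $\Gamma^0$ and $\Gamma^x$ do not meet, or $\tau^*\ge n^{0.99}$ and there are $c\log n$ scales which are good for their tie for all $\zeta$ sufficiently near $\xi$.
\end{lemma}

Fix $S$ and scales $m_1>\dots>m_J$ in $[n^{0.01},n^{0.95}]$, with $m_{k+1}\le2^{-j_0}m_k$ for a large constant $j_0$. Write $t_k=t_{m_k}(\tau)$ and $t_{J+1}=\tau$, and restrict $\MM$ to ties with $t_1\ge1$. Let
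\[
 \pi_k=\big(\zeta,\ \tau,\ y,\ g_{t_k},\ \text{the sites after time }t_k\big).
\]
Thus $\pi_k$ forgets everything before time $t_k$ except the profile. It determines the arms after time $t_k$, the vector $\hat K$, the next map $\pi_{k+1}$, and the event $\mG_k$ that $m_k$ is good. Let $N_k$ be the number of good scales among $m_1,\dots,m_{k-1}$. Let $\Sigma_{k,r}$ be the image under $\pi_k$ of the signed measure $\sigma1_{\{N_k=r\}}\MM$. Writing $\pi_{k+1}$ also for the induced map on measures, we have
\begin{equation}\label{recur}
 \Sigma_{k+1,r}=\pi_{k+1}\big(1_{\mG_k^c}\Sigma_{k,r}+1_{\mG_k}\Sigma_{k,r-1}\big).
\end{equation}
We denote total variation by $|\cdot|$. The following lemma is the only place where $d\ge2$ is used. It is proved, along with Lemma \ref{many}, in Section \ref{S:cancel}.

\begin{lemma}\label{cancel}
Given $R,\rho,\kappa,\delta,\Lambda$, one can choose the events $\mE_m(t')$ and constants $j_0,c_2>0$ so that for large $n$ and all $k,r$, as $\ve\to0$,
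\[
 \big|\pi_{k+1}(1_{\mG_k^c}\Sigma_{k,r})\big|\le\big|1_{\mG_k^c}\Sigma_{k,r}\big|-c_2\big|1_{\mG_k}\Sigma_{k,r}\big|+o(1).
\]
\end{lemma}

From \eqref{recur} and Lemma \ref{cancel},
\[
 |\Sigma_{k+1,r}|\le|\Sigma_{k,r}|-(1+c_2)|1_{\mG_k}\Sigma_{k,r}|+|1_{\mG_k}\Sigma_{k,r-1}|+o(1).
\]
When we multiply by $(1+c_2)^r$ and sum over $r$, the terms containing $\mG_k$ cancel. So by induction and \eqref{limit},
\[
 \sum_r(1+c_2)^r|\Sigma_{J+1,r}|\le1+o(1).
\]
Since $\hat K$ is a function of $\pi_{J+1}$, it follows that for every $r_0$,
\begin{equation}\label{split}
 \Big|\int\sigma\hat K\,d\MM\Big|\le8(1+c_2)^{-r_0}+8\,\MM(\sigma\ne0,\ N_{J+1}<r_0)+o(1).
\end{equation}
We average this over random choices of $S$ and of the $m_k$, made independently of the sites. Take $S$ as in Lemma \ref{many}. Mark each scale independently with probability $\frac12$, and let the $m_k$ be the marked scales in $[n^{0.01},n^{0.95}]$ for which the next $j_0$ smaller scales are unmarked. Of any given $c\log n$ scales, at least $c'\log n$ are then selected, except with probability $n^{-c'}$. Taking $r_0=c'\log n$, we obtain \eqref{goal} from \eqref{limit}, \eqref{split} and Lemma \ref{many}.

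We may assume that $c_1\le1/400$. Choose $\chi\in(0.33,1/3)$ with $3\chi>1-2c_1$, and suppose $n$ is a large $\chi$-record. Then $Q_n\ge Q_1n^\chi\ge n^{0.33}$. Integrate Lemma \ref{ibp} along a ray, using $|K|\le8$ for $|x|<n^{-1/400}W_n$ and \eqref{goal} beyond. With Lemma \ref{lower} this gives
\[
 cQ_n^2\le Cn^{-c_1}W_n,\qquad\text{that is,}\qquad Q_n^3\le Cn^{1-2c_1},
\]
which is false for large $n$. So there are only finitely many $\chi$-records, and $Q_m\le Cm^\chi$ for all scales $m$. For an arbitrary $n$, apply Lemma \ref{reg}(ii) and \eqref{diam} at the scale $m\in[n,2n)$. This gives \eqref{conc} and completes the proof of Theorem \ref{main}.

\section{Proofs of Lemmas \ref{reg} and \ref{lower}}\label{S:apriori}

\begin{proof}[Proof of Lemma \ref{reg}]
We use $m$-units, and first prove (ii) for the interval $[0,\frac14]$. For a scale $l\le m$ let $\lambda=l/m$. An \emph{$l$-link} is a pair of points $(s,x),(s+\lambda,y)$, where $x,y\in\lambda\ZZ^d$ and $s\in[-1,1]$ is a multiple of $\max(\lambda/4,1/m)$. Its surplus has norm at most $\lambda^{1/4}$. Let $Z_l$ be the supremum of $|G|/\max(w(x),w(y))$ over $l$-links. A union bound gives $\|Z_l\|\le C\lambda^{1/4}\log(2/\lambda)$, so $Z^*=1+\sum_lZ_l$ has bounded norm.

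Let $s<t$ lie in $[-1,1]$. If $t-s\le8/m$ then $|G(x,s;y,t)|\le C$ deterministically. Otherwise, partition $[s,t]$ into two end pieces with lengths in $[1/m,2/m]$ and dyadic intervals, boundedly many of each length, so that adjacent pieces have comparable lengths. At each division point, round the position of the chord from $x$ to $y$ to $\lambda\ZZ^d$, where $\lambda$ is the larger adjacent dyadic length. The rounding adds at most $C\sum\lambda\le C$ to the quadratic cost. Following geodesics between the rounded points, we get
\[
 G(x,s;y,t)\ge-CZ^*\max(w(x),w(y)).
\]
If $[s,t]\subset[0,\frac14]$, extend the chord at both ends by times comparable to $t-s$, and round, to obtain a link with $\lambda\in[4(t-s),8(t-s))$. The surplus of the link is at least $G(x,s;y,t)-C$ plus the surpluses of the two extensions. So the lower bound just proved gives the matching upper bound.

Next consider $k$ consecutive blocks of length $\frac14$. The \emph{skeleton} of a path is the sequence $x_0,\dots,x_k$ of its positions at the ends of the blocks, and $z_i$ is the point of $\ZZ^d$ nearest to $x_i$. Let $S_i(z,z')$ be the supremum of $|G|$ across block $i$, with endpoints in the unit cubes centered at $z$ and $z'$. By shear invariance $\|S_i(z,z')\|\le C$. Every path with $z_0=0$ satisfies
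\begin{equation}\label{skel}
\begin{gathered}
 L(\gamma)\le\sum_i\Big(S_i(z_{i-1},z_i)+d-\tfrac12|z_i-z_{i-1}|^2\Big)
 \le\Pi-\tfrac14\sum_i|z_i-z_{i-1}|^2,\\
 Ee^{c\Pi}\le C^k .
\end{gathered}
\end{equation}
Here $\Pi$ is the supremum of $\sum_i(S_i+d-\frac14|z_i-z_{i-1}|^2)$ over lattice sequences from $0$. The moment bound follows by replacing the supremum with a sum and using the independence of the blocks. Also, the gain from $0$ to $0$ is at least $-\sum_iS_i(0,0)$. Taking $k=8$ we get $\|G_{2m}\|\le CQ_m$, and hence $Q_{2m}\le CQ_m$. Now (ii) follows from the case already proved, at scale $64m$. From here on we use \eqref{skel} with blocks of length $1$.

The first inequality in (i) holds by definition. For the second, let $G^{(k)}=G(0,0;0,k)$, and let $H^{(k)}$ be the best gain between the same points with skeleton in $B(k^2)$. By \eqref{skel},
\[
 0\le G^{(k)}-H^{(k)}\le\Big(\Pi+\sum_iS_i(0,0)-ck^3\Big)_+,
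\]
which has bounded norm. The supremum $Y_i$ of $|G|$ across block $i$, with endpoints in $B(4k^2)$, has norm at most $C\log k$. When the blocks are revealed in order, the martingale differences of $H^{(k)}$ are bounded by $Y_i+EY_i$. Multiplying their conditional moment generating functions, we get
\begin{equation}\label{mart}
 \|H^{(k)}-EH^{(k)}\|\le Ck^{1/2}\log k,
\end{equation}
and the same bound follows for $G^{(k)}$. Rounding the midpoint of the skeleton for $H^{(2k)}$ to $k^{-2}\ZZ^d$ costs at most $C(1+Y_k+Y_{k+1})$. A union bound over the rounded midpoints then gives
\[
 EG^{(2k)}\le2EG^{(k)}+Ck^{1/2}\log^2k .
\]
Since $EG^{(k)}/k\to0$, iteration yields $0\le-EG^{(k)}\le Ck^{1/2}\log^2k$. So $\|G_{km}\|\le Ck^{3/4}Q_m$ for all scales $k$, and (i) follows.

By (i), if $l\le m$ and an interval is $Z$-regular in $l$-units, then
\begin{equation}\label{convert}
 \text{it is $CZ(Q_l/Q_m)\log(2m/l)$-regular in $m$-units.}
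\end{equation}
To prove (iii), choose $\lambda=l/m$ so small that, with high probability, the geodesics in question stay in a fixed ball, and all surpluses in that ball during $[0,\lambda]$ and $[t-\lambda,t]$ are smaller than $\delta/8$ in absolute value. Rerouting a geodesic during these two intervals, so as to move its ends by $\eta$, costs at most $\delta/2+C\eta/\lambda$.
\end{proof}

We need to know that records are not isolated. Let $m$ be a $\beta$-record, let $\beta'<\beta$, and let $k_0\le m$ be a scale. If $l$ maximizes $Q_l/l^{\beta'}$ over $l\le m/k_0$, then $l$ is a $\beta'$-record, and Lemma \ref{reg}(i) gives $(l/m)^{\beta-\beta'}\ge ck_0^{-3/4}$. Thus
\begin{equation}\label{subrec}
 \text{there is a $\beta'$-record $l$ with } k_0\le m/l\le C(k_0,\beta,\beta').
\end{equation}

\begin{lemma}\label{nondeg}
There is $c_0\in(0,1)$ such that $P(G_l>c_0Q_l)\ge c_0$ for every large $l$ which is a $\beta$-record for some $\beta>1/4$.
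\end{lemma}

\begin{proof}
Use $l$-units and write $G=G(0,0;0,1)$. At such a record $Q_l=\|G_l\|$, so $Ee^{|G|}=2$. Splitting $[0,1]$ into a large fixed number of blocks, and applying \eqref{skel} in the units of those blocks, we get $Ee^{4|G|}\le C$. Hence $E|G|\ge c$.

Suppose $P(G>\delta)<\delta$ with $\delta$ small. Then $P(G<-2b)\ge2b$ for a constant $b>0$ independent of $\delta$. By Lemma \ref{reg}(iii) there is $\eta$ such that, with probability at least $b$, all surpluses across a block with endpoints in a given ball of radius $\eta$ are below $-b$. Fix a large scale $r$ and let $k=r^{10}$. If $\delta$ is small enough and $l$ is large, then Lemma \ref{reg} and \eqref{skel} show that the following hold together with probability at least $\frac12$. All surpluses across the first $k$ blocks with endpoints in $B(k^2)$ are at most $1/k$. The geodesic from $(0,0)$ to $(k,0)$ has its skeleton in $B(k^2)$, and has gain at least $-Ck^{3/4}$.

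On this event let $G^i$ be the surplus of the geodesic in block $i$. The nonnegative numbers $(1/k-G^i)+|x_i-x_{i-1}|^2$ have sum at most $Ck^{3/4}$, so some $r$ consecutive ones have sum at most $Cr^{-3/2}$. In these blocks $G^i>-b$, and the skeleton moves a total distance at most $Cr^{-1/4}<\eta/2$. The probability that such a run exists is at most $Ck^C(1-b)^r$, which is less than $\frac12$ for large $r$. This is a contradiction.
\end{proof}

The next lemma produces small regions which attract geodesics and force them to meet. Let $A\subset\RR^d$ be finite. We call a time interval of length at most $\eta$ a \emph{peak interval} for $A$, with \emph{height} $U$ and \emph{margin} $M$, if the following hold.
\begin{itemize}
\item[(P1)] Every path over a subinterval which does not stay in one of the balls $B(a,\eta)$, $a\in A$, satisfies $L(\gamma)\le w(\gamma)-(\diam\gamma)^2/\eta$.
\item[(P2)] For each $a\in A$, the best gain of a path over the whole interval which stays in $B(a,\eta)$ lies in $[U-1,U]$. Any two such paths with gains greater than $U-M$ meet.
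\end{itemize}

\begin{lemma}\label{peak}
There is a constant $C_0$ with the following property. Let $\beta>1/4$, $R\ge1$, $M>\log(e+R+1)$ and $\eta\in(0,1)$. For every large $\beta$-record $m$ there are, in $m$-units, numbers $\theta\le\eta$ and $U\in[2M,C_0M]$ as follows. If $A\subset B(R)$ consists of one point, or of two points more than $2\eta$ apart, there is an event $\mP_A$, determined by the sites in $[0,\theta]\times\bigcup_{a\in A}B(a,\eta)$, given which $[0,\theta]$ is a peak interval for $A$, with height $U$ and margin $M$, with probability at least $1-\eta$. Moreover $P(\mP_A)\ge c(\beta,R,M,\eta)>0$.
\end{lemma}

\begin{proof}
By \eqref{subrec}, take a record $l$ as in Lemma \ref{nondeg} with $m/l$ large but bounded. Let $q=Q_l/Q_m$, and let $H$ be a large constant multiple of $M$. Choose a scale $k$ with $H\le c_0kq<2H$, and put $\theta=kl/m$ and $r=\theta^{1/4}$. By Lemma \ref{reg}(i),
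\[
 k\ge(m/l)^{1/4},\qquad\theta\le CH(l/m)^{1/4},\qquad W_l/W_m\le r^2 .
\]
Let $F_j$ be the best gain of a path over $[0,\theta]$ in $B(jr)$, and let $p(u)=P(F_3>u)$. We claim that, with constants independent of $H$,
\begin{equation}\label{tails}
 p(H)\ge e^{-C_1k},\qquad p(H/2)\le e^{-ck},\qquad p(C_2H)\le e^{-3C_1k}.
\end{equation}
For the first bound, apply Lemma \ref{nondeg} in each of the $k$ blocks of length $l/m$, requiring also that the geodesic stay within $CW_l/W_m$ of $0$. For the others, apply \eqref{skel} at scale $jl$ and sum over the at most $k^C$ starting cubes. This gives
\[
 p(u)\le k^CC^{k/j}\exp\big(-cu/(j^{3/4}q)\big).
\]
Take $j$ to be a large constant for the second bound, and $j=1$ for the third.

Except with probability $e^{-3C_1k}$, the regularity constants of the $k$ blocks in $l$-units have sum at most $Ck$. In that case \eqref{convert} shows that \eqref{diam} holds in $[0,\theta]$ with $Z=CH\log(m/l)$, which is much smaller than $r^2/\theta$. Hence
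\begin{equation}\label{wide}
 L(\gamma)\le-(\diam\gamma)^2/\eta\quad\text{if $\gamma$ enters $B(R+1)$ and $\diam\gamma\ge r/2$.}
\end{equation}
Covering $B(3r)$ by boundedly many balls, we deduce that $P(F_1>u)\ge cp(u)$ for $0<u\le H$.

If $H/M$ is a large enough constant, then by \eqref{tails} there is $u$ with $[u,u+M]\subset[H/2,H]$ and $p(u+M)\ge p(u)^{3/2}$. Choose $U\in[u+M,C_2H+1]$ so that the event
\[
 \mP=\{F_1>u+M,\ U-1\le F_3\le U\}
\]
has probability at least $cH^{-1}P(F_1>u+M)$. Let $\mP_A$ be the intersection of the translates of $\mP$ by the points of $A$.

Three events have conditional probability near $1$ given $\mP_A$, when $m/l$ is large. The first is \eqref{wide}, because $P(\mP_A)\ge cH^{-2}e^{-2C_1k}$. The second is that the bound in (P1) holds for all paths avoiding the balls $B(a,r)$. This event has probability near $1$ by \eqref{convert}, it is independent of the conditions on $F_1$, and the conditions on $F_3$ cost only a factor $CH^2$. The third is that any two paths over $[0,\theta]$ in $B(a,3r)$ with gains above $u$ meet. Here we use the BK inequality for marked Poisson processes \cite{vdB96}, which bounds the probability that two increasing events occur on disjoint sets of sites by the product of their probabilities. It bounds the probability of failure at $a$ by $p(u)^2$, which is $o(P(\mP))$. The three events imply (P1) and (P2).
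\end{proof}

\begin{proof}[Proof of Lemma \ref{lower}]
Use $n$-units, and choose $M$ so large that $P(h(0)\le M)\ge\frac12$. Apply Lemma \ref{peak} at time $\frac12$, with $A=\{0\}$ and a large margin, and use regularity before and after the peak. This gives $R,p>0$ such that, with probability at least $p$, some path over $[0,1]$ from $0$ stays in $B(R)$ and has gain at least $M+1$. Independently, with probability at least $\frac12$, all paths from $x$ avoiding $B(R)$ have gain at most $M$. If $|x|=R_*$ is large, then by \eqref{diam} all other paths from $x$ have negative gain, except with probability $p/4$. So $P(h(0)-h(x)\ge1)\ge p/4$.
\end{proof}

\section{Proofs of Lemmas \ref{many} and \ref{cancel}}\label{S:cancel}

We need three facts about geodesics, all stated in $m$-units. In the first, the value of a path is its gain plus a fixed function of its endpoints.

\begin{lemma}\label{anti}
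Let $r_0<r_1<r_2$, and condition on all sites outside $[r_0,r_2]\times B(R+2)$. Consider the event that two paths which stay in $B(R)$ during $[r_0,r_2]$ both have values within $\ve$ of the best value, while their bends at $r_0,r_1,r_2$ differ by at least $\kappa$. Its conditional probability is at most $C\ve$, where $C$ depends only on $d,R,\kappa$ and the $r_i$.
\end{lemma}

\begin{proof}
We may suppose the bends differ by $\kappa/d$ in a coordinate direction $e$. Let $\phi$ be the tent function on $[r_0,r_2]$ with $\phi(r_1)=1$. Take an independent Poisson configuration $\omega'$ and a uniform $b\in[-1,1]$. Shear $\omega'$ by $b\phi e$, and fill the cylinder with the sites that land in it. This produces the correct law.

Shearing a path changes its value by $-2b\,e\cdot\text{bend}-b^2\int\dot\phi^2$. Let $\Phi(b)$ be the supremum of $\text{value}-2b\,e\cdot\text{bend}$, computed with $\omega'$, over paths which stay in $B(R+1)$ during $[r_0,r_2]$. This function is convex and $C$-Lipschitz. All these paths are still available after the shear. So if the event occurs at $b$, two affine minorants of $\Phi$, with slopes differing by $2\kappa/d$, are within $\ve$ of $\Phi$ at $b$. For $u=2d\ve/\kappa$ this gives
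\[
 \Phi(b+u)+\Phi(b-u)-2\Phi(b)\ge2\ve .
\]
The left side is nonnegative and has integral at most $Cu^2$. So these values of $b$ have measure at most $C\ve$.
\end{proof}

\begin{lemma}\label{close}
Given $R,\delta>0$ there are $\rho_0>0$ and a finite set $\mathcal T\subset[0,1]$ such that for every large $0.3$-record $m$ the following has probability at least $1-\delta$. Any two geodesics over $[0,1]$ with endpoints in $B(R)$, which are within $\rho_0$ of each other at all times in $\mathcal T$, meet.
\end{lemma}

\begin{proof}
By \eqref{subrec}, take a $0.28$-record $l$ with $k=m/l$ large but bounded, and use $l$-units. Let $\psi_i(x,y)$ be the supremum of the $r\in[0,1]$ such that any two geodesics across block $i$ from $B(x,r)$ to $B(y,r)$ meet. It is continuous in $(x,y)$. For $\lambda\in[0,1]$ let $H_\lambda$ be the maximum of
\[
 \sum_{i=1}^k\big(L(x_{i-1},i-1;x_i,i)-\lambda\psi_i(x_{i-1},x_i)\big)
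\]
over skeletons in $B(k^2)$ with $x_0=x_k=0$. We claim that the maximizer satisfies $E\sum_i\psi_i\ge ck$.

Take the peaks of Lemma \ref{peak} at scale $l$, with $M$ large and $\eta$ small. Call $(i,z)$ \emph{receptive} if, given the sites outside the cylinder of a peak placed at $(i-\frac12,z)$ and given the event $\mP_{\{z\}}$, we have a peak interval about $z$ with probability at least $\frac12$. This fails with probability at most $2\eta$. Let $Z_i(z)$ be the regularity constant of block $i$ about $z$, and put
\[
 S_i'(z)=Z_i(z)+\tfrac12\log(1/\eta)\,1_{\{(i,z)\text{ is not receptive}\}} .
\]
This has bounded norm, so the moment bound in \eqref{skel} also holds with $S_i+S_i'$ in place of $S_i$. Since $H_\lambda\ge-k-\sum_iS_i(0,0)$, the maximizer satisfies
\[
 E\sum_i\big(S_i'(z_{i-1})+|z_i-z_{i-1}|^2\big)\le Ck,
\]
with $C$ independent of $M$ and $\eta$. Call block $i$ \emph{tame at $z$} if $z_{i-1}=z$, $(i,z)$ is receptive, and $Z_i(z)+|z_i-z|\le C'$. For a large constant $C'$ and small $\eta$, the expected number of tame blocks is at least $k/2$.

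Suppose block $i$ is tame at $z$, and take $z$ as the origin. Replace the sites in the cylinder by any sites which produce a peak interval. Let $g(x)$ and $f(y)$ be the best contributions of the earlier and later blocks when $(x_{i-1},x_i)=(x,y)$, normalized to vanish at the old maximizer. They are unaffected by the replacement. By the optimality of the old maximizer,
\[
 g(x)+f(y)\le C+\tfrac54(|x|^2+|y|^2).
\]
Routes avoiding the cylinder have total at most $C$. By regularity, (P1) and (P2), routes entering it have total at most $U+C-\frac14(|x|^2+|y|^2)$. The old endpoints, joined through the peak, give at least $U-C$. So the new maximizer has $|x|,|y|\le C''$, where $C''$ does not depend on $M$. If $M$ is large, every geodesic across the block with endpoints in $B(C''+1)$ passes through the peak and gains more than $U-M$ there. By (P2), $\psi_i=1$ for the new maximizer. Thus
\[
 P(\psi_i=1,\ |x_{i-1}-z|\le C'')\ge cP(\text{block $i$ is tame at }z),
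\]
and summing over $z$ and $i$ proves the claim.

Integrating over $\lambda$ gives $E(H_0-H_1)\ge ck$. The proof of \eqref{mart} applies to $H_\lambda$. So, outside an event whose probability decays faster than any power of $k$, we have $H_0-H_1\ge ck/2$ and $\max_iZ_i(0)\le\log^2k$. In that case the skeleton of a geodesic over $[0,k]$ with endpoints in $B(d)$ has steps at most $k^{2/3}$, and moving its endpoints within $B(d)$ costs at most $Ck^{2/3}$. Hence this skeleton satisfies
\[
 H_0-Ck^{2/3}\le H_1+\sum_i\psi_i,
\]
and some $\psi_i\ge c/4$. By shear invariance and a union bound, with probability near $1$ the same holds for all geodesics with endpoints in $B(RW_m/W_l)$. Such a geodesic meets every geodesic whose skeleton is within $c/8$ of its own. Since $k$ is bounded, the lemma follows.
\end{proof}

Let $g$ be a continuous function which is bounded above. A \emph{$g$-geodesic} is a path starting at time $0$ which maximizes $g(\gamma(0))+L(\gamma)$ among paths with the same terminal point.

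\begin{lemma}\label{basin}
Given $R,\delta>0$ there is $\rho>0$ such that for every large $0.3$-record $m$ and every $g$, the following has probability at least $1-\delta$. If $\sup|g'-g|\le\rho$ and $X$ is a $g'$-geodesic over $[0,4]$ in $B(R)$, then every $g'$-geodesic ending in $\{1\}\times B(X(1),\rho)$ meets $X$.
\end{lemma}

\begin{proof}
We discard finitely many events, each of arbitrarily small probability. First, we may suppose that $[0,4]$ is $C$-regular. Let $\gamma$ be a $g'$-geodesic as in the statement which does not meet $X$. Comparing $\gamma$ with a path from $X(0)$, and $X$ with a path from $\gamma(0)$, we get
\[
 |\gamma(0)-\gamma(1)|^2-\tfrac14|\gamma(0)-X(4)|^2\le Cw(\gamma(0)).
\]
So $\gamma$ stays in a fixed ball. By Lemma \ref{close}, $|\gamma(s)-X(s)|>\rho_0$ for some $s\in\mathcal T$.

Apply Lemma \ref{close} also to $[2,3]$ and $[3,4]$. Two geodesics in $B(R)$ which are close at the relevant times meet in both intervals, and so agree at time $3$. Hence $X(3)$ belongs to a set of bounded cardinality which is determined by the sites after time $2$.

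Continue $\gamma$ by a geodesic to $(\frac32,X(\frac32))$, and then along $X$. Given $\ve>0$, Lemma \ref{reg}(iii) shows that for small $\rho$ both this path and $X$ are within $\ve$ of optimal among paths to $(3,X(3))$, with initial function $g$. They stay in a fixed ball, and their bends at $s,\frac32,2$ differ by at least $\frac23\rho_0$. By Lemma \ref{anti} and a union bound over $s$ and $X(3)$, this has probability at most $C\ve$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{many}]
We may suppose that $[0,1]$ is $C\log n$-regular in $n$-units. Cutting at times $s$ and $t$, as for \eqref{diam}, then shows that in these units $|\Gamma(t)-\Gamma(s)|\le|t-s|^{1/2}\log n$ for $\Gamma=\Gamma^0,\Gamma^x$. So if the paths meet, \eqref{range} gives
\begin{equation}\label{late}
 \tau:=\tau^*\ge n^{1-1/200}/\log^3n\ge n^{0.99}.
\end{equation}
Let $p\in\ZZ^d$ be nearest to the position of the meeting site, and let $\zeta_0$ be the integer nearest to $\xi$. There are at most $n^C$ possible triples $(\tau,p,\zeta_0)$. So we may use any statement about a fixed triple whose failure probability is a sufficiently high negative power of $n$.

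\emph{Confinement.} Let $2^I\le\tau<2^{I+1}$ and $I_0=\lfloor0.95\log_2n\rfloor+4$. For either path $\Gamma$ put
\[
 u_i=W_{2^i}^{-1}\max_{\tau-2^i\le s\le\tau}|\Gamma(s)-p|,
\]
and let $v_i$ be its mean velocity over $[\tau-2^i,\tau-2^{i-1}]$. For $1\le i<I$, let $Z_i$ be the regularity constant of $[\tau-2^{i+1},\tau-2^{i-1}]$ about $p$, in $2^i$-units. Those of equal parity are independent, so we may suppose $\sum_iZ_i\le C\log n$. On this interval $\Gamma$ is within $CW_{2^i}e_i$ of its chord, where $e_i=Z_i+\log(e+u_{i+1})$. In particular $|v_i-v_{i+1}|\le C2^{-i}W_{2^i}e_i$. Put $e_I=2^I|v_I|/W_{2^I}$. By the H\"older bound, \eqref{late} and Lemma \ref{reg}(i), we have $e_I\le n^{1/400}$.

Now $2^{j/2}\le W_{2^{i+j}}/W_{2^i}\le C2^{7j/8}$, and after time $\tau-1$ the path moves at most $C(1+|v_1|)$ before reaching the meeting site. Summing the changes in velocity, and then the displacements, we get
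\[
 u_i\le C\sum_{j=1}^I2^{-|i-j|/8}e_j .
\]
Multiply by $\min(1,2^{-(i-I_0)/16})$ and sum over $i$. The term $e_I$ contributes $O(1)$ by \eqref{late}. The logarithms of the $u_j$ are absorbed into the left side, at a cost of $C\log n$. Therefore
\begin{equation}\label{sumu}
 \sum_{i\le I_0}u_i\le C\log n .
\end{equation}

\emph{Counting.} By \eqref{range} and Lemma \ref{reg}(i), the ratio $Q_m/m^{0.3}$ is at most $Cn^{0.0045}$ for $m\le n^{0.01}$, and at least $cn^{0.0075}$ at the last scale below $n^{0.95}$. It grows by a bounded factor at each step. So the number $n_0$ of $0.3$-records in $[n^{0.01},n^{0.95}]$ is at least $c\log n$. For each of them, the condition $\tau-t_m(\tau)\ge8m$ prescribes one binary digit of $\tau-S$. Except with probability $n^{-c}$, it holds for at least $n_0/3$ of them. We now condition on $S$ and discard five sets of these scales, each of size at most $n_0/100$. At scale $m$ we take $z$ to be the lattice point nearest to $p$ in $m$-units.

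We use twice the following observation. Suppose each scale has an associated event, which fails with conditional probability at most $\delta$ given the events for all scales at least $2^j$ times larger. Splitting into residue classes, we see that the probability of $n_0/100$ failures is at most $n\delta^{n_0/(100j)}$. For small $\delta$ this is an arbitrarily high negative power of $n$.

First, by \eqref{sumu} we can choose $R$ so that (G1) holds outside one such set. Second, apply Lemma \ref{basin} at each remaining scale, with $g$ the profile at time $t_m(\tau)$ for $\zeta=\zeta_0$. For $\zeta$ near $\xi$ the profile differs from $g$ by at most $1\le\rho Q_m$. So the observation allows us to choose $\rho$ such that (G2) holds outside a second set. Call the scales that are left \emph{separated}.

Third, given $j_1$, choose $j_2$ so large that outside a third set, each separated scale $m$ has a separated scale $m'$ with $2^{j_1}\le m/m'\le2^{j_2}$. This is possible because the exceptions number at most $j_1(1+\log_2n/(j_2-j_1))$. Use $m$-units, let $D=\Gamma^x-\Gamma^0$ and $W'=W_{m'}/W_m$, and let $s$ be the time which is called $1$ in the units of $m'$. By (G2) at scale $m'$, we have $|D(s)|\ge\rho W'$, while $0<\tau-s\le16m'/m$. Also $|D(2)|\le2R$. Fourth, by \eqref{sumu}, outside a fourth set we have $|D(t'')|\le C\Lambda^{-1/2}$, with $C$ independent of $\Lambda$. So the linear interpolation of $D$ between $2$ and $t''$ has size at most
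\[
 CRm'/m+C\Lambda^{-1/2}\le CR2^{-j_1/8}W'+C\Lambda^{-1/2}
\]
at time $s$. Choosing $j_1$ large, then $j_2$, then $\Lambda$, we make this less than $\rho W'/2$. This gives (G3) for some $\kappa>0$.

Finally, the events in (G4) are independent for scales whose ratios exceed $16\Lambda$. By the observation, (G4) holds outside a fifth set when $\delta$ is small. At least $n_0/4$ good scales remain.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cancel}]
We use $m_k$-units with the origin of time at $t_k$. Until Step 5 we fix $\zeta$, $t_k$, $t'$ and $z$, and take $z=0$. We choose large constants $R',R_1,R_2$, a large power of two $N$, and a small $\eta$, in that order. In Steps 2--4, the bounds on gains have constants independent of $N$ and $\eta$.

\emph{Step 1. The construction.} Let $s_j=1+j/N$, and let $\mB=(1,t'']\times B(R_1)$ be the \emph{box}. The sites outside $\mB$ form the \emph{exterior}. Fix a finite $\rho/4$-net in $B(R)$. Given net points $a_1,a_2$ at distance at least $\rho$, put $e=(a_1-a_2)/2$. Since $d\ge2$, there is a vector $e'$ orthogonal to $e$ and of the same length. Write $\langle u,v\rangle=\frac12(a_1+a_2)+ue+ve'$, let $\vartheta=\rho/(4R)$, and define
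\begin{gather*}
 p_1^\pm=\langle\pm1,\vartheta\rangle,\qquad p_2^\pm=\langle\mp1,-\vartheta\rangle,\\
 q_1=\langle0,2\rangle,\qquad q_2=\langle0,-1\rangle,\qquad q_0=\langle0,\tfrac32-\tfrac23\vartheta\rangle .
\end{gather*}
We will make one arm follow $p_1^\pm,q_1,q_0$ and the other follow $p_2^\pm,q_2,q_0$. Changing the sign exchanges the origins of the two arms. The following facts are immediate from the coordinates.
\begin{itemize}
\item The distance $|q_i-p_i^\pm|$ does not depend on the sign, and is less than $|q_i-p_{3-i}^\pm|$.
\item The vectors $q_1-p_1^\pm$ and $q_2-p_2^\pm$ are linearly independent.
\item The quantity $|q_i-p_i^\pm|^2+\frac12|q_0-q_i|^2$ is the same for $i=1,2$.
\end{itemize}
Choose a closed disc $\mathcal D$ about $0$ in the span of $e,e'$, of radius at most $\rho/4$, so small that for $b\in\mathcal D$ the point $q_i$ is closer to $p_i^\pm+b$ than to $p_{3-i}^\pm+b$, and $b\mapsto(|q_i-p_i^\pm-b|^2)_{i=1,2}$ is a diffeomorphism onto its image.

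We use three peak intervals from Lemma \ref{peak}. The first starts at $s_1$, is for $\{p_1^\pm,p_2^\pm\}$, and has margin $100R^2N$ and height $U_1$. The second starts at $s_2$ and is for $\{q_1,q_2\}$, and the third starts at $s_4$ and is for $\{q_0\}$. These two have margin $N^2$ and height $U_2$. Let $\mE_{m_k}(t')$ be the event that:
\begin{itemize}
\item[(E1)] $[0,t']$ is $R'$-regular;
\item[(E2)] the probability of (E1) given the exterior is at least $0.99$;
\item[(E3)] for all $a_1,a_2$, each of the second and third intervals is a peak interval with probability at least $0.99$, given the exterior and its event $\mP_A$.
\end{itemize}
By Markov's inequality this event has probability at least $1-\delta$ when $R'$ is large and $\eta$ is small.

\emph{Step 2. Admissible exteriors.} Call $(a_1,a_2)$ \emph{admissible} for an exterior if, with positive conditional probability, there is a tie of tolerance $1$ (in the original units) which is good with the given $t_k,t',z$, and for which $a_1,a_2$ are the net points nearest to $X(1),Y(1)$. Fix such an exterior and pair, and one such \emph{old} filling of the box. Let $\alpha_1=X(0)$ and $\alpha_2=Y(0)$. By (G2) these depend only on the exterior and the pair.

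Let $f_s(y)$ be the best gain from $(s,y)$ to the final time. Subtract constants from $g$ and $f$ so that $g_0(\alpha_1)=0$ and the old best value is $0$. For $1\le s\le t''$ we claim that the old profiles satisfy
\begin{equation}\label{old}
 |g_s(y)|+|f_s(y)|\le C(1+|y|^2).
\end{equation}
The lower bounds follow from (E1), by joining $(s,y)$ to $X$ at times $0$ and $t'$. The upper bounds then follow from $g_s+f_s\le0$.

We now refill the box. After time $s_2$ we use Poisson sites conditioned on the second and third events $\mP_A$. By (E2) and (E3), with probability at least $0.9$ we obtain two peak intervals, and the remaining intervals of $[s_2,t']$ are $R'$-regular. Fix such a \emph{late filling}. Splitting paths at their last visit to $\mB$, we see that \eqref{old} still holds for $f_s$ after the third peak. Splitting also at the first visit, we see that complete paths which avoid $B(R_1)$ during $[s_0,s_5]$ have value at most $C$.

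\emph{Step 3. The early filling.} Fix a sign. Let $\omega'$ be a Poisson configuration on $[s_0,s_2]\times\RR^d$, conditioned on the first event $\mP_A$, and let $b$ be uniform in $\mathcal D$. Shear $\omega'$ by $b\phi$, where $\phi$ is the tent function on $[s_0,s_2]$ with $\phi(s_1)=1$, and fill the early part of $\mB$ with the sites that land in it. The law of the whole filling has a density bounded uniformly in $m_k$. Call $(\omega',b)$ \emph{valid} if:
\begin{itemize}
\item[(a)] $\omega'$ has its peak interval, and is $R'$-regular before and after it;
\item[(b)] after the filling, \eqref{diam} holds with $Z=R'$ for all paths over subintervals of $[s_0,s_2]$ which avoid $B(R_1/2)$.
\end{itemize}

Suppose $(\omega',b)$ is valid, and let $\gamma$ be a path over $[s_0,s_2]$ which enters $B(R_1)$. Cut it each time it completes a crossing of $B(R_1)\setminus B(R_1/2)$. Every piece either stays in the closure of $B(R_1)$ or avoids $B(R_1/2)$. By (a) or (b), a piece of diameter $r$ has gain at most $CN-cNr^2$, with $C,c$ independent of $R_1$ when $N$ is large. All pieces but two have $r\ge R_1/2$. So for large $R_1$,
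\begin{equation}\label{early}
 L(\gamma)\le CN-cN(\diam\gamma)^2,
\end{equation}
again with $C,c$ independent of $R_1$. By (a), this bound also holds in the sheared $\omega'$ itself.

Consider the best path from the profile $g_{s_0}$ to a point $(s_2,y)$ with $y\in B(q_i,\eta)$, first in the sheared $\omega'$. The route through the peak at $p_i^\pm+b$ has value $U_1-N|q_i-p_i^\pm-b|^2+O(1)>0$. By \eqref{old} and \eqref{early}, paths leaving $B(R_1/4)$ have negative value. Routes through the other peak, or through neither, are worse by $cN$. Starting at distance $r$ from $p_i^\pm+b$ costs $Nr^2-O(1)$. So the best path stays in $B(R_1/4)$, uses this peak, and starts within $O(N^{-1/2})$ of it. By \eqref{early} it is also the best path in the refilled configuration. Thus
\begin{equation}\label{entry}
 g_{s_2}(y)=U_1-N|q_i-p_i^\pm-b|^2+O(1),\qquad y\in B(q_i,\eta).
\end{equation}
By (G2), the best path to $(s_2,y)$ comes from $\alpha_i$ when the sign is $+$, and from $\alpha_{3-i}$ when it is $-$.

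A path is in \emph{channel $i$} if it stays in $B(q_i,\eta)$ during the second peak interval. Let $g^i(y)$ be the best value of such a path to $(s_3,y)$, and put $v_i=g^i(q_i)$. By \eqref{entry},
\begin{equation}\label{vi}
 v_i=U_1+U_2-N|q_i-p_i^\pm-b|^2+O(1).
\end{equation}
We claim that there is a square $\mathcal S$ of side $cN$, centered at the main term of \eqref{vi} for $b=0$, such that for either sign
\begin{equation}\label{dens}
 P\big((\omega',b)\text{ is valid},\ (v_1,v_2)\in dv\big)\ge cN^{-2}\,dv\quad\text{on }\mathcal S.
\end{equation}
Call the sites of $\omega'$ in $B(R_1/3)$ the \emph{core}. Let $\tilde v(b)$ be the value of $(v_1,v_2)$ computed with only those paths which, before the shear, stay in $B(R_1/3)$ during $[s_0,s_2]$. This is a $CN$-Lipschitz function of $b$ determined by the core, and it equals $(v_1,v_2)$ for valid fillings. With probability at least $\frac12$, the core is one given which (a) has probability at least $\frac12$. For such a core, $\tilde v$ satisfies \eqref{vi} for all $b\in\mathcal D$. By Brouwer's theorem its range contains $\mathcal S$. By the Lipschitz bound, each subset of $\mathcal S$ has a preimage of at least $cN^{-2}$ times its area. Finally, (b) is independent of the core and of $b$, and has probability at least $0.99$ by (E2). So, given such a core and any $b$, the filling is valid with probability at least $0.49$. This proves \eqref{dens}.

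\emph{Step 4. The profile forgets the sign.} Combining \eqref{early}, (P1) and \eqref{diam}, we see that for $j\in\{3,5\}$ every path over $[s_0,s_j]$ which enters $B(R_1)$ satisfies
\begin{equation}\label{crude}
 L(\gamma)\le J(\gamma)+CN-cN\max|\gamma|^2 .
\end{equation}
Here $J(\gamma)$ is its gain in those of the second and third peak intervals during which it stays in one of the small balls.

Let $|y|\le N$. As the points of entry to and exit from the second peak vary in $B(q_i,\eta)$, the value before the peak changes by $O(1)$, by \eqref{entry}, and the gain from the peak to $(s_3,y)$ changes by $O(\log N)$. So the path attaining $g^i(y)$ gains more than $U_2-N^2$ in the peak. Now take two valid early fillings, of either sign, and mark quantities for the second with a bar. By (P2), the paths attaining $g^i(y)$ and $\bar g^i(q_i)$ meet in the peak. Exchanging their later parts gives
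\[
 g^i(y)+\bar g^i(q_i)\le\bar g^i(y)+g^i(q_i),
\]
and by symmetry there is equality. Hence
\begin{equation}\label{rank}
 g^i(y)=v_i+\Phi_i(y)\qquad\text{for }|y|\le N,
\end{equation}
where $\Phi_i$ does not depend on the early filling.

Consider the best path to an arbitrary point $(s_3,y)$. If $|y|\le R_2$, it is in one of the channels, since by \eqref{old} and \eqref{crude} all other paths have value at most $CN$. If $|y|>R_2$, the old geodesic from $(0,\alpha_1)$ to $(s_3,y)$ avoids $\mB$, so $g_{s_3}(y)\ge-C|y|^2$. Then by \eqref{crude}, either the best path avoids $\mB$, or it is in a channel and $|y|\le N$. With \eqref{rank} this shows that \emph{the whole profile $g_{s_3}$ depends on a valid early filling only through $(v_1,v_2)$.}

Next, by \eqref{crude} and Step 2, every complete path whose value is within $O(N)$ of the best is in one of the channels, has $|\gamma(s_3)|\le N$, and gains more than $U_2-N^2$ in the third peak. The best complete path $X_i$ in channel $i$ is of this kind. By \eqref{rank}, its continuation after $s_3$ does not depend on the early filling, and its value is $v_i+\varphi_i$, where
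\[
 \varphi_i=\max(\Phi_i+f_{s_3})=U_2-\tfrac12N|q_0-q_i|^2+O(\log N).
\]
By the choice of $q_0$, the line $v_1+\varphi_1=v_2+\varphi_2$ passes within $O(\log N)$ of the center of $\mathcal S$. The paths $X_1$ and $X_2$ meet in the third peak, by (P2). Between the peaks they follow their chords, so they do not meet during $[s_2,s_3]$. Suppose that
\begin{equation}\label{strip}
 0<(v_1+\varphi_1)-(v_2+\varphi_2)<\ve/Q_{m_k}.
\end{equation}
Just as before \eqref{limit}, there is then an $\ve$-tie with arms $X=X_1$ and $Y=X_2$, provided $\ve$ is below a positive threshold which depends only on the exterior and the late filling. This tie has $s_3\le\tau\le s_5$, so it belongs to $\mG_k^c$. We choose $j_0$ with $2^{j_0}\ge16N\Lambda$, so that $t_{k+1}\ge s_3$ for this tie.

\emph{Step 5. The cancellation.} Given $\zeta$ and $t_k$, the variable $\sigma1_{\{N_k=r\}}$ is a function of the sites before $t_k$ and of the pair $(X(0),Y(0))$, and it is antisymmetric in this pair. Average it over those sites, conditionally on the profile at time $t_k$, and call the result $D$. Thus $D$ is an antisymmetric function of the pair, which depends on $\zeta$, $t_k$ and the profile but not on $\ve$. Since the later sites are independent of the earlier ones, $\Sigma_{k,r}=\pi_k(D\MM)$.

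For each exterior let $D^*$ be the largest value of $|D(\alpha_1,\alpha_2)|$ over admissible pairs, or $0$ if there are none. Put
\[
 \mathcal I=\frac1{Q_{m_k}}\int_\RR\ \sum_{t_k,t',z}ED^*\,d\zeta .
\]
By (G1), (G3) and Lemma \ref{anti}, a good $\ve$-tie with given $t_k,t',z$ exists with probability at most $C\ve/Q_{m_k}$, given the exterior. It has $|D|\le D^*$. The event that there are several ties after time $t_k$ is determined by $\pi_k$, so by \eqref{limit} it contributes $o(1)$ to $\int|D|\,d\MM$. Hence
\begin{equation}\label{upper}
 |1_{\mG_k}\Sigma_{k,r}|=\int_{\mG_k}|D|\,d\MM\le C\mathcal I+o(1).
\end{equation}

For each exterior with $D^*>0$, carry out the construction with a maximizing pair. By \eqref{dens}, we can thin the valid early fillings so that, for each sign, $(v_1,v_2)$ has exactly the same constant density on $\mathcal S$. Keep the ties produced by \eqref{strip}, weight them by $d\zeta/2\ve$, and sum over $t_k,t',z$ and the two signs. The fillings have bounded densities, and a given tie arises from boundedly many $(t',z)$, because $X(s_3)$ is within a bounded distance of $z$. So after dividing by a constant we have a measure $\MM'\le1_{\mG_k^c}\MM$. The strip \eqref{strip} cuts from $\mathcal S$ an area of order at least $\ve/Q_{m_k}$, so by Fatou's lemma
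\begin{equation}\label{lowerI}
 \liminf_{\ve\to0}\int|D|\,d\MM'\ge c\,\mathcal I .
\end{equation}
In particular $\mathcal I$ is finite.

For each exterior and late filling, Step 4 shows that the two signs give the same image under $\pi_{k+1}$. By Step 3, they carry the opposite weights $D(\alpha_1,\alpha_2)$ and $D(\alpha_2,\alpha_1)$. So $\pi_{k+1}(D\MM')=0$, and
\begin{align*}
 \big|\pi_{k+1}(1_{\mG_k^c}\Sigma_{k,r})\big|
 &=\big|\pi_{k+1}\big(D(1_{\mG_k^c}\MM-\MM')\big)\big|\\
 &\le\big|1_{\mG_k^c}\Sigma_{k,r}\big|-\int|D|\,d\MM' .
\end{align*}
The lemma now follows from \eqref{upper} and \eqref{lowerI}.
\end{proof}

\end{document}
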